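\documentclass[12pt,a4paper,parskip=half,abstracton]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\title{Quantum cellular automata, squeezing and finite decomposition complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By means of transfers and additivity we show that the classification of quantum cellular automata of small range on a finite-dimensional complex does not depend on the range, and that it is governed by a homology theory whose coefficients are the classification groups of the lattices $\Z^d$.
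\end{abstract}

\tableofcontents

\section{Introduction}

For a metric space $Y$ we consider quantum cellular automata over $Y$. These are automorphisms of a tensor product of matrix algebras which are placed at a locally finite family of points of $Y$. A \emph{$\delta$-automaton} spreads every factor over a distance of at most $\delta$. An automaton is \emph{$\delta$-trivial} if, after adding idle factors (ancillas), it becomes a quantum circuit in which the widths of the layers add up to at most $\delta$. Two automata $\alpha,\beta$ are \emph{$\delta$-equivalent} if $\alpha\otimes\beta^{-1}$ is $\delta$-trivial. Precise definitions are given in Section~\ref{sec:controlled}.

On an infinite lattice one can disregard the size of $\delta$. On a compact space this is impossible, since every automaton is a single large gate. One has to fix a small scale, and the basic question is whether the resulting classification depends on this choice. Our main result says that it does not. Simplicial complexes will always carry the $\ell^1$-metric in barycentric coordinates.

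\begin{theorem}\label{thm:main}
For every $n$ there are constants $\e_n>0$ and $C_n\ge2$ with the following property. Assume:
\begin{enumerate}
\item $K$ is a locally finite simplicial complex of dimension at most $n$.
\item $0<\delta\le\e\le\e_n$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(a)] Every $\e$-automaton over $K$ is $C_n\e$-equivalent to a $\delta$-automaton.
\item[(b)] Every $\e$-trivial $\delta$-automaton over $K$ is $C_n\delta$-trivial.
\end{enumerate}
\end{theorem}

Up to a change of the constants, the same holds for closed Riemannian manifolds. The theorem implies that, for small $\delta$, the $\delta$-automata modulo $C_n\delta$-equivalence form an abelian group $Q(K)$ which is independent of $\delta$ (Corollary~\ref{kor:group}).

Freedman, Haah and Hastings \cite{FHH} introduced coherent families, i.e., sequences of automata of shrinking range in which each member is equivalent to the next at its own scale. They constructed such families for certain translation invariant automata. To our knowledge, it has remained open whether an arbitrary automaton of small range belongs to one. The answer is positive in every dimension.

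\begin{kor}\label{kor:coherent}
Let $\e\le\e_n/(2C_n+2)$. Every $\e$-automaton $\alpha_0$ over $K$ extends to a sequence of $2^{-k}\e$-automata $\alpha_k$ such that $\alpha_k$ and $\alpha_{k+1}$ are $C_n2^{-k}\e$-equivalent for all $k$. The term $\alpha_k$ is determined by $\alpha_0$ up to $C_n2^{-k}\e$-equivalence.
\end{kor}

Part (b) yields a gap between constant and linear circuit depth.

\begin{kor}\label{kor:gap}
For every $d$ there are $c,C>0$ with the following property. Let $\alpha$ be an $r$-automaton over $(\Z/L)^d$, where $r\ge1$. Assume that $\alpha$ is, with ancillas, a circuit of depth $D$ whose gates have diameter at most $w$, and that $Dw\le cL$. Then $\alpha$ is, with ancillas, a circuit of depth $d+2$ whose gates have diameter at most $Cr$.
\end{kor}

We next compare $Q$ with the theory on infinite spaces. For a discrete metric space $X$ of bounded geometry let $Q^b(X)$ be the group of automata of finite spread, modulo those which are $\delta$-trivial for some finite $\delta$. Let $P_R(X)$ denote the Rips complex.

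\begin{theorem}\label{thm:fdc}
Assume:
\begin{enumerate}
\item $X$ has bounded geometry.
\item $X$ has finite decomposition complexity.
\end{enumerate}
Then the forget-control map $\beta_X\colon\colim_R Q(P_R(X))\to Q^b(X)$ is an isomorphism.
\end{theorem}

Together, the two theorems relate the classification on compact spaces to the classification on the lattices $\Z^d$.

\begin{theorem}\label{thm:homology}\mbox{}
\begin{enumerate}
\item $Q$ is a homotopy invariant functor on finite complexes.
\item For a non-empty subcomplex $L$ of a finite complex $K$ there is an exact sequence
\[Q(L)\to Q(K)\to Q(K/L)\to Q(\Sigma L)\to Q(\Sigma K)\to\cdots\ .\]
\item For $d\ge1$ we have
\[Q(S^d)\cong Q^b(\Z^d)\qquad\text{and}\qquad Q(T^d)\cong\bigoplus_{k=1}^d Q^b(\Z^k)^{\binom dk}\ .\]
\end{enumerate}
\end{theorem}

Thus the groups $Q(\Sigma^jK)$ form the non-positive degrees of a reduced homology theory. We do not compute the groups $Q^b(\Z^d)$ for $d\ge3$, and none of our statements bounds the number of ancillas.

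Automata in dimension one were classified by Gross, Nesme, Vogts and Werner \cite{GNVW}, and in dimension two by Freedman and Hastings \cite{FH}. In these dimensions independence of the scale is a by-product of the classification. This route is not available in higher dimensions, where new examples appear \cite{HFH}; for translation invariant Clifford automata see \cite{Haah}. Ji and Yang \cite{JY} have built an $\Omega$-spectrum from automata on the lattices $\Z^d$, and Ludewig \cite{Lud} has placed it in a coarse homology theory. These theories concern automata which are controlled by some unspecified bound. Theorem~\ref{thm:main} instead compares two given scales on one, possibly finite, system.

Theorem~\ref{thm:fdc} is modelled on a theorem of Bunke, Engel, Kasprowski and Winges \cite{BEKW}. Building on \cite{GTY,RTY}, they showed that a coarse homology theory needs only two further properties for its forget-control map to be an equivalence on spaces of finite decomposition complexity. The first is a transfer from a space to a sequence of copies of it. The second is an additivity property which assembles information from the individual copies. We need uniform constants, so we do not apply their theorem, but we use two quantitative tools which resemble these properties:
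\begin{enumerate}
\item additivity, which says that arbitrarily many trivializations can be run in parallel (Section~\ref{sec:add});
\item a transfer, which distributes an automaton over a sequence of copies of the system and gains arbitrary control over one real function (Section~\ref{sec:transfer}).
\end{enumerate}
The formula for the transfer is an Eilenberg swindle in the tradition of Pedersen and Weibel \cite{PW}, and resembles Kitaev's pump for invertible states. The circuit for $\alpha\otimes\alpha^{-1}$ on which it rests is from \cite{ANW,GNVW}. The models for Theorem~\ref{thm:main} are the stability and squeezing theorems of controlled algebra \cite{Quinn,Bartels,PY}. The main new point is that the transfer of an arbitrary automaton is concentrated near a diagonal, and that the transfer of a circuit is a circuit concentrated there as well.

\section{Controlled automata}\label{sec:controlled}

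\subsection{Spread and circuits}

A \emph{spin system} is a set $I$ of sites together with a non-zero finite-dimensional Hilbert space $H_i$ for every $i$ in $I$. For a subset $J$ of $I$ we let $\cA(J)$ be the algebraic tensor product of the algebras $\operatorname{End}(H_i)$ for $i$ in $J$. It is the commutant of $\cA(I\setminus J)$ in $\cA(I)$. By an automorphism of $I$ we mean a $*$-automorphism of $\cA(I)$.

Let $\alpha$ be an automorphism of $I$, and let $x\colon I\to Y$ be a map to a metric space.
\begin{ddd}\mbox{}
\begin{enumerate}
\item $\alpha$ \emph{couples} $i$ to $j$ if $\alpha(\cA(\{i\}))$ does not commute with $\cA(\{j\})$.
\item The \emph{$x$-spread} of $\alpha$ is the supremum of $d(x(i),x(j))$ over all such pairs.
\item $\alpha$ is \emph{supported in $J$} if it fixes $\cA(I\setminus J)$ pointwise.
\end{enumerate}
\end{ddd}

Every site $i$ is coupled to finitely many sites, and $\alpha(\cA(\{i\}))$ lies in the algebra of these sites. If $\alpha$ couples $i$ to $j$, then $\alpha^{-1}$ couples $j$ to $i$. So the spread is invariant under inversion and subadditive under composition. An automorphism supported in $J$ preserves $\cA(J)$, and hence has the form $\alpha|_J\otimes\id$.

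\begin{ddd}
A \emph{gate} consists of a finite set $J$, called its support, and the conjugation by a unitary in $\cA(J)$. A \emph{layer} is a family of pairwise commuting gates such that every site lies in finitely many of the supports. The \emph{$x$-width} of a layer is the supremum of the diameters of the sets $x(J)$.
\end{ddd}

We identify a layer with the product of its gates, which is an automorphism whose spread is bounded by the width. If a layer is conjugated by $\alpha$, then each support is replaced by the set of sites to which it is coupled. Hence the result is again a layer, and the $x$-width grows by at most twice the $x$-spread of $\alpha$.

\begin{rem}
We allow the gates of a layer to overlap. This makes no difference for the spaces we consider. For complexes see Lemma~\ref{lem:regroup}. Over a space of bounded geometry, a layer of finite width splits into finitely many layers of disjoint gates by a colouring of the space.
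\end{rem}

We consider two copies $I\times\{1,2\}$ of the system and write $\alpha^{(\ell)}$ for $\alpha$ acting on the copy $\ell$. For a subset $S$ of $I$ let $\sigma_S$ be the layer which swaps $(i,1)$ and $(i,2)$ for all $i$ in $S$. We set
\[[\alpha]_S:=\alpha^{(1)}\,\sigma_S\,(\alpha^{(1)})^{-1}\,\sigma_S\ .\]
Assume that $\alpha$ has $x$-spread at most $s$.

\begin{lem}\label{lem:swap}\mbox{}
\begin{enumerate}
\item We have $[\alpha]_I=\alpha\otimes\alpha^{-1}$.
\item If both copies are placed by $x$, then $[\alpha]_S$ is a product of two layers of widths at most $2s$ and $0$. If the second copy is placed by a map within distance $s$ of $x$, then the widths are at most $3s$ and $s$.
\item Let $a$ be in $\cA(J\times\{1,2\})$. If all sites within distance $2s$ of $J$ belong to $S$, then $[\alpha]_S^{\pm1}(a)=(\alpha\otimes\alpha^{-1})^{\pm1}(a)$. If none of them does, then $[\alpha]_S^{\pm1}(a)=a$.
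\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from $\sigma_I\alpha^{(1)}\sigma_I=\alpha^{(2)}$. For the second we use the layers $\alpha^{(1)}\sigma_S(\alpha^{(1)})^{-1}$ and $\sigma_S$. For the third we apply the four factors to $a$ one after the other. The support never leaves the $2s$-neighbourhood of $J$, and there $\sigma_S$ agrees with $\sigma_I$ or with the identity, respectively.
\end{proof}

\subsection{Additivity}\label{sec:add}

A map $x\colon I\to Y$ is \emph{locally finite} if preimages of compact sets are finite.

\begin{ddd}
An \emph{automaton over $Y$} is an automorphism $\alpha$ of a spin system together with a locally finite map $x$ to $Y$.
\begin{enumerate}
\item It is a \emph{$\delta$-automaton} if its $x$-spread is at most $\delta$.
\item It is \emph{$\delta$-trivial} if there is a further locally finite spin system over $Y$ such that $\alpha\otimes\id$ is a finite product of layers whose widths add up to at most $\delta$.
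\item It is \emph{$\delta$-equivalent} to $\beta$ if $\alpha\otimes\beta^{-1}$ is $\delta$-trivial.
\end{enumerate}
\end{ddd}

These notions are unaffected if we add or discard sites outside of a set in which $\alpha$ is supported. By Lemma~\ref{lem:swap}, a $\delta$-automaton is $2\delta$-equivalent to itself. Similarly, if $\alpha$ is $\delta$-equivalent to an $s$-automaton $\beta$, and $\beta$ is $\delta'$-equivalent to $\gamma$, then $\alpha$ is $(\delta+\delta'+2s)$-equivalent to $\gamma$. We use these facts without further comment.

The following observation is our version of additivity. Consider a family of automata whose total system is locally finite. If every member is a product of $D$ layers of widths at most $w_1,\dots,w_D$, then so is their tensor product. The bound does not depend on the size of the family, and this has two consequences.

Let $\delta>0$, and let $(x^t)_{t\in[0,1]}$ be a family of locally finite maps $I\to Y$ which is continuous for the supremum metric.

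\begin{prop}\label{prop:homotopy}
If $\alpha$ has $x^t$-spread at most $\delta$ for all $t$, then $(\alpha,x^0)$ and $(\alpha,x^1)$ are $6\delta$-equivalent.
\end{prop}
\begin{proof}
We choose $0=t_0<\dots<t_m=1$ such that consecutive maps $x^{t_k}$ are within distance $\delta$, and we set $\alpha_k:=(\alpha,x^{t_k})$. Then
\[\alpha_0\otimes\alpha_m^{-1}\otimes\bigotimes_{0<k<m}(\alpha_k^{-1}\otimes\alpha_k)=\bigotimes_{0\le k<m}(\alpha_k\otimes\alpha_{k+1}^{-1})\ .\]
By Lemma~\ref{lem:swap} and additivity, the large tensor product on the left is a product of layers of total width $2\delta$, and the one on the right is a product of layers of total width $4\delta$.
\end{proof}

\begin{prop}\label{prop:flasque}
Every $\delta$-automaton over $Y\times[0,\infty)$ is $6\delta$-trivial.
\end{prop}
\begin{proof}
Let $\alpha_k$ be the automaton shifted by $k\delta$. The union of these systems is locally finite, and we argue as before with the identity
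\[\alpha_0\otimes\bigotimes_{k\ge1}(\alpha_k^{-1}\otimes\alpha_k)=\bigotimes_{k\ge0}(\alpha_k\otimes\alpha_{k+1}^{-1})\ .\qedhere\]
\end{proof}

\subsection{Transfers}\label{sec:transfer}

We fix a spin system $I$, a function $f\colon I\to[0,1]$, a number $\e>0$ and an integer $m\ge1/\e$. We form the system
\[\hat I:=I\times\{0,\dots,2m\}\ ,\qquad y(i,\ell):=\frac{\ell}{2m}\ .\]
Maps defined on $I$ are considered as maps on $\hat I$ via the projection. We put
\[S_j:=\{f\ge j/m\}\subseteq I\ ,\qquad\Delta(w):=\{|f-y|\le w\}\subseteq\hat I\ .\]
If $\gamma$ is an automorphism of $I\times\{1,2\}$, then $\gamma^{(k,\ell)}$ denotes $\gamma$ acting on $\hat I$, with the copy $k$ in the first and the copy $\ell$ in the second role. For an automorphism $\alpha$ of $I$ we set
\[U(\alpha):=\prod_{j=1}^m[\alpha]_{S_j}^{(2j,\,2j-1)}\ ,\qquad V(\alpha):=\prod_{j=1}^m[\alpha]_{S_j}^{(2j-2,\,2j-1)}\ .\]
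In each of these products the factors act on disjoint pairs of copies.

\begin{ddd}
The \emph{transfer} of $\alpha$ along $f$ is the automorphism
\[\tr(\alpha):=V(\alpha)^{-1}\,\alpha^{(0)}\,U(\alpha)\]
of $\hat I$.
\end{ddd}

\begin{prop}\label{prop:transfer}
Assume that $\alpha$ has $f$-spread at most $\e$.
\begin{enumerate}
\item $\tr(\alpha)$ has $y$-spread at most $1/m$ and is supported in $\Delta(4\e)$.
\item If $\alpha$ has $x$-spread at most $s$ for some map $x\colon I\to Y$, then $\tr(\alpha)$ has $x$-spread at most $5s$. If $x$ is locally finite, then $(\tr(\alpha),x)$ is $6s$-equivalent to $(\alpha,x)$.
\end{enumerate}
\end{prop}
\begin{proof}
We abbreviate $U:=U(\alpha)$ and $V:=V(\alpha)$. Each of them only couples equal or adjacent copies, which gives the bound on the $y$-spread.

Let $a$ be an operator on the site $(i,\ell)$, and let $y:=\ell/2m$. The factors of $U$ and $V$ which act on the copy $\ell$ have their threshold $j/m$ within $1/m\le\e$ of $y$. We apply the third part of Lemma~\ref{lem:swap} to the map $f$.

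If $f(i)<y-4\e$, then $\ell\ne0$, and all three factors of $\tr(\alpha)$ fix $a$. If $f(i)>y+4\e$, then $\ell\ne2m$. In this case $\alpha^{(0)}U$ sends $a$ to the operator $\alpha(a)$ (for even $\ell$) or $\alpha^{-1}(a)$ (for odd $\ell$) in the same copy. This operator is supported on sites with $f>y+3\e$. There $V^{-1}$ acts on the copy $\ell$ as $\alpha^{-1}$ (for even $\ell$) or as $\alpha$ (for odd $\ell$). So $\tr(\alpha)$ fixes $a$ in both cases.

By Lemma~\ref{lem:swap} and additivity, $U$ and $V$ are products of layers of total $x$-width at most $2s$. This bounds the $x$-spread. The last claim follows from
\[\tr(\alpha)\otimes\alpha^{-1}=(V^{-1}\otimes\id)\,(\alpha^{(0)}\otimes\alpha^{-1})\,(U\otimes\id)\ .\qedhere\]
\end{proof}

If $\alpha$ is a circuit, then the definition exhibits $\tr(\alpha)$ as a circuit, but its gates are scattered over all of $\hat I$. We need a circuit which stays near the diagonal.

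\begin{prop}\label{prop:circuit}
For every $D$ there is a constant $C$ with the following property. If $\alpha$ is a product of $D$ layers of $f$-width at most $\e$, then $\tr(\alpha)$ is a product of $5D$ layers such that:
\begin{enumerate}
\item All gates are supported in $\Delta(C\e)$.
\item The $y$-widths are at most $C/m$.
\item For every map $x\colon I\to Y$, the $x$-widths are at most $C$ times the largest $x$-width of the given layers.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on $D$, starting from $\tr(\id)=\id$. Let $\alpha$ be a product of $D-1$ layers as in the statement, and let $g$ be a further such layer. We set $w:=2D\e$ and define:
\begin{enumerate}
\item[--] $g_j$ as the product of those gates of $g$ whose support lies in $\{f\ge j/m-w\}$,
\item[--] $h_j$ as the product of those gates of $g_j$ whose support does not lie in $S_j$.
\end{enumerate}
Note that $g_0=g$.

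We fix $j$ and write $\sigma:=\sigma_{S_j}$. The $f$-spread of $\alpha$ is at most $(D-1)\e$, so $[\alpha]_{S_j}$ and $\sigma$ are supported over $\{f\ge j/m-2(D-1)\e\}$. The gates of $g$ which do not belong to $g_j$ are supported outside of this set. Hence they cancel in the following expression:
\[[g\alpha]_{S_j}=g^{(1)}\,[\alpha]_{S_j}\,\sigma(g^{(1)})^{-1}\sigma=g_j^{(1)}\,[\alpha]_{S_j}\,\sigma(g_j^{(1)})^{-1}\sigma\ .\]
Conjugation by $\sigma$ moves a gate supported in $S_j$ from the first copy to the second. Therefore
\begin{equation}\label{eq:galpha}
[g\alpha]_{S_j}=g_j^{(1)}\,[\alpha]_{S_j}\,(g_j^{(2)})^{-1}\,n_j\ ,\qquad n_j:=h_j^{(2)}\cdot\sigma(h_j^{(1)})^{-1}\sigma\ .
\end{equation}
We introduce the following products over $j=1,\dots,m$:
\begin{gather*}
A:=\prod g_j^{(2j)}\ ,\qquad A':=\prod g_j^{(2j-2)}\ ,\qquad B:=\prod g_j^{(2j-1)}\ ,\\
N:=\prod n_j^{(2j,\,2j-1)}\ ,\qquad N':=\prod n_j^{(2j-2,\,2j-1)}\ .
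\end{gather*}
By \eqref{eq:galpha} we have $U(g\alpha)=A\,U(\alpha)B^{-1}N$ and $V(g\alpha)=A'\,V(\alpha)B^{-1}N'$. Since $A$ commutes with $\alpha^{(0)}$, we obtain
\begin{equation}\label{eq:recursion}
\tr(g\alpha)=N'^{-1}\cdot B\,\big(V(\alpha)^{-1}MV(\alpha)\big)\,\tr(\alpha)\,B^{-1}\cdot N\ ,\qquad M:=A'^{-1}g^{(0)}A\ .
\end{equation}

The automorphism $M$ acts as $g_{j+1}^{-1}g_j$ on the copy $2j$ for $j<m$, as $g_m$ on the copy $2m$, and trivially on the odd copies. So $M$ is a layer. Both $N$ and $N'$ are products of two layers. Every gate of $M$, $N$ and $N'$ lies over the support of a gate of $g$, involves at most two adjacent copies, and is supported in $\Delta(w+2\e)$.

Let $s$ be the largest $x$-width of the given layers. The automorphisms $V(\alpha)$ and $B$ have $f$-spread at most $2D\e$, $y$-spread at most $1/2m\le\e$, and $x$-spread at most $2Ds$. So conjugating a layer by them preserves the three assertions, up to an increase of $C$ which only depends on $D$. The claim now follows from \eqref{eq:recursion} and the induction hypothesis.
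\end{proof}

\section{Stability}

\subsection{Structure of the proof}

We regard the points of a simplicial complex as finitely supported probability measures on its vertex set.

\begin{ddd}
A complex is \emph{$n$-coloured} if its vertices are partitioned into $n$ classes such that every simplex has at most one vertex in each class.
\end{ddd}

The proof of Theorem~\ref{thm:main} has the following steps:
\begin{enumerate}
\item On an $n$-coloured complex we transfer along the $n$ functions which record the mass of the colours, and reconstruct a point of the complex from the new coordinates (Proposition~\ref{prop:squeeze}). This decreases the spread arbitrarily and preserves circuits of bounded depth.
\item Every trivialization over a finite-dimensional complex can be arranged to have bounded depth (Lemma~\ref{lem:regroup}).
\item The old and the new positions are compared by Proposition~\ref{prop:homotopy}. The cost of this comparison depends on the spread of the automaton, but not on how far the sites have moved.
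\end{enumerate}

\subsection{Squeezing over coloured complexes}

Let $K$ be an $n$-coloured complex, not necessarily locally finite. Let $I$ be a spin system with a map $\mu\colon I\to K$.

\begin{prop}\label{prop:squeeze}
For all $n$ and $D$ there is an integer $C\ge1$ with the following property. Let $0<\e\le1/C$ and $\eta>0$, and let $\alpha$ have $\mu$-spread at most $\e$. Then there are a spin system $I'$, a finite-to-one map $p\colon I'\to I$, a map $\mu'\colon I'\to K$ and an automorphism $\theta$ of $I'$ such that:
\begin{enumerate}
\item We have $\supp\mu'(i)\subseteq\supp\mu(p(i))$ for all $i$, and $\theta$ has $\mu'$-spread at most $\eta$.
\item If $\alpha$ has $x$-spread at most $s$ for some $x\colon I\to Y$, then $\theta$ has $xp$-spread at most $Cs$. If $x$ is locally finite, then $(\theta,xp)$ is $Cs$-equivalent to $(\alpha,x)$.
\item If $\alpha$ is given as a product of $D$ layers of $\mu$-width at most $\e$, then $\theta$ is a product of $C$ layers of $\mu'$-width at most $\eta$. For every $x$, their $xp$-widths are at most $C$ times the largest $x$-width of the given layers.
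\end{enumerate}
\end{prop}
\begin{proof}
Let $f_c(i)$ be the mass which $\mu(i)$ gives to the colour $c$. If it is positive, then we let $v_c(i)$ be the vertex which carries it. We have $|f_c(i)-f_c(i')|\le\|\mu(i)-\mu(i')\|$.

We choose $m\ge1/\e$ and transfer successively along $f_1,\dots,f_n$. After each step we discard the sites outside of the set $\Delta(-)$ provided by Proposition~\ref{prop:transfer}, or by Proposition~\ref{prop:circuit} in the situation of 3. We obtain an automorphism $\theta$ of a system $I'$ whose sites are pairs $(i,y)$ with $y$ in $[0,1]^n$. Let $p$ be the projection. The two propositions imply 2 and the assertions in 3 about the number of layers and their $xp$-widths.

We also apply them with $\mu$, and with the coordinates $y_c$ created in earlier steps, in the role of $x$. This gives a constant $C'$, depending only on $n$ and $D$, such that the following holds for $w:=C'\e$:
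\begin{enumerate}
\item[--] Every site $(i,y)$ satisfies $|y_c-f_c(i)|\le w$ for all $c$.
\item[--] If $(i,y)$ and $(i',y')$ are coupled by $\theta$, or lie in the support of a common gate, then $\|\mu(i)-\mu(i')\|\le w$ and $\|y-y'\|_1\le C'/m$.
\end{enumerate}
We can assume that $C$ is so large that $3nw\le1/2$. We define
\[\nu(i,y):=\sum_{c=1}^n\max(y_c-2w,0)\,v_c(i)\ ,\qquad\mu':=\nu/\|\nu\|\ .\]
This makes sense, since $y_c>2w$ implies $f_c(i)>w$, and since $\|\nu\|\ge1-3nw\ge1/2$. The condition on the supports is clear.

Consider two sites as in the second item above. If $y_c>2w$, then $\mu(i)$ gives mass more than $w$ to $v_c(i)$. So $\mu(i')$ gives positive mass to this vertex, and $v_c(i')=v_c(i)$. The same holds if $y'_c>2w$. Consequently
\[\|\mu'(i,y)-\mu'(i',y')\|\le4\|\nu(i,y)-\nu(i',y')\|\le4\|y-y'\|_1\le4C'/m\ .\]
This is at most $\eta$ if $m$ was chosen large enough.
\end{proof}

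\subsection{Circuits have bounded depth}

Consider a finite product of layers. We order its gates by the transitive closure of the following relation: $g<h$ if $g$ belongs to a layer which acts earlier than that of $h$, and the supports of $g$ and $h$ intersect. If $\cI$ is a downward closed set of gates, then the circuit is equal to the circuit formed by $\cI$, followed by the circuit formed by the remaining gates. Indeed, this rearrangement only interchanges commuting gates. If the widths add up to at most $\delta$, then the union of the supports along a chain has diameter at most $\delta$.

The next lemma is the usual regrouping of a circuit along light cones. Let $K$ be a locally finite complex of dimension at most $n$.

\begin{lem}\label{lem:regroup}
There is a constant $C$, depending only on $n$, with the following property. If $0<\delta\le1/C$, then a product of layers over $K$ of total width at most $\delta$ is a product of $n+2$ layers of width at most $C\delta$, each consisting of gates with disjoint supports.
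\end{lem}
\begin{proof}
Set $L:=4(n+3)\delta$. For $a=1,\dots,n+2$ we call the numbers $kL+4a\delta$, for integers $k\ge0$, the $a$-thresholds. A point of $K$ is $a$-good if all its barycentric coordinates have distance at least $2\delta$ from the $a$-thresholds. A vanishing coordinate excludes no $a$, and any other coordinate excludes at most one. So every point is $a$-good for some $a$.

We put two $a$-good points in the same class if their coordinates are not separated by an $a$-threshold at any vertex. The classes have diameter at most $2(n+1)L$, and different classes have distance at least $4\delta$.

Choose a site in the support of every gate. Let $\cI_a$ be the downward closure of the set of gates whose chosen site is $b$-good for some $b\le a$. Then $\cI_0$ is empty and $\cI_{n+2}$ contains all gates. The circuit is the product of the circuits formed by the sets $\cI_a\setminus\cI_{a-1}$. Every gate in such a set is supported in the $\delta$-neighbourhood of a class of $a$-good points. These neighbourhoods are pairwise disjoint. They contain finitely many sites, since balls of radius less than $2$ in $K$ are relatively compact. So the gates in each neighbourhood compose to a single gate.
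\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The barycentric subdivision of $K$ is $(n+1)$-coloured, and its metric is bi-Lipschitz equivalent to that of $K$ with constants depending only on $n$. So we can assume that $K$ is $(n+1)$-coloured. In the following, $C$ denotes constants which depend only on $n$.

Let $(\alpha,\mu)$ be an automaton over $K$, and let $(\theta,p,\mu')$ be given by Proposition~\ref{prop:squeeze}. By the condition on the supports,
\begin{equation}\label{eq:line}
x^t:=(1-t)\,\mu p+t\,\mu'
\end{equation}
is a continuous family of locally finite maps to $K$. The $x^t$-spread of $\theta$ is bounded by the maximum of its $\mu p$-spread and its $\mu'$-spread.

For (a) we take $\eta:=\delta$. Then $(\theta,\mu')$ is a $\delta$-automaton. It is $C\e$-equivalent to $(\theta,\mu p)$ by Proposition~\ref{prop:homotopy}, and the latter is $C\e$-equivalent to $(\alpha,\mu)$.

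For (b) we replace $\alpha$ by $\alpha\otimes\id$ and use Lemma~\ref{lem:regroup} to write it as a product of $n+2$ layers of width at most $C\e$. We apply Proposition~\ref{prop:squeeze} with $\eta$ so small that, by its third part, $(\theta,\mu')$ is a $\delta$-trivial $\delta$-automaton. We then use its second part for $x=\mu$ and $s=\delta$. It shows that $(\theta,\mu p)$ is a $C\delta$-automaton which is $C\delta$-equivalent to $(\alpha,\mu)$. Proposition~\ref{prop:homotopy}, applied to \eqref{eq:line}, shows that $(\theta,\mu p)$ is $C\delta$-equivalent to $(\theta,\mu')$. Hence $\alpha$ is $C\delta$-trivial.\qed

Let $0<\delta\le\e\le\e_n/(2C_n+2)$.

\begin{kor}\label{kor:group}
The $\delta$-automata over $K$ modulo $C_n\delta$-equivalence form an abelian group $Q^\delta(K)$ under the tensor product. The map $Q^\delta(K)\to Q^\e(K)$ is an isomorphism.
\end{kor}
\begin{proof}
Composing or tensoring two $C_n\delta$-equivalences gives a $(2C_n+2)\delta$-equivalence. By (b) it can be improved to a $C_n\delta$-equivalence. So we have an equivalence relation which is compatible with $\otimes$, and $\alpha^{-1}$ represents the inverse of $\alpha$. The map is surjective by (a) and injective by (b).
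\end{proof}

We write $Q(K)$ for this group. By (b), the class of a $\delta$-automaton vanishes if and only if the automaton is $\e_n$-trivial. Since $\delta$ can be taken arbitrarily small, $Q$ is functorial for proper Lipschitz maps.

\begin{rem}\label{rem:lip}
Suppose that a space is homeomorphic to $K$ by a map which is bi-Lipschitz after truncating both metrics at $1$. Then Theorem~\ref{thm:main}, Lemma~\ref{lem:regroup} and the definition of $Q$ carry over to this space, with constants depending on it. This applies to closed Riemannian manifolds and to the spaces $T^j\times\R^k$.
\end{rem}

Corollary~\ref{kor:coherent} follows by choosing representatives of the class of $\alpha_0$ in the groups $Q^{2^{-k}\e}(K)$.

For Corollary~\ref{kor:gap} we rescale $(\Z/L)^d$ into the unit torus $T^d$. If $r/L$ is small, then we apply (b) with $\delta=r/L$ and Lemma~\ref{lem:regroup}, and finally move every ancilla to a nearest lattice point. Otherwise $L$ is bounded by a constant multiple of $r$, and a single gate suffices.

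\section{Finite decomposition complexity}

\subsection{The forget-control map}

Let $X$ be a discrete metric space of bounded geometry. The Rips complex $P_R(X)$ has as simplices the subsets of diameter at most $R$. It is locally finite and finite-dimensional. We choose a map $\rho\colon P_R(X)\to X$ which sends every measure to a point of its support. If $\|\mu-\mu'\|<2$, then the supports intersect, and so $d(\rho(\mu),\rho(\mu'))\le2R$.

Composing positions with $\rho$ therefore defines a homomorphism $Q(P_R(X))\to Q^b(X)$. By Lemma~\ref{lem:swap} it does not depend on $\rho$. These homomorphisms assemble to the forget-control map $\beta_X$.

Assume from now on that $X$ has finite decomposition complexity \cite{GTY}. We only use the following consequence, see \cite{DZ}. For every increasing sequence $r_1<r_2<\cdots$ there are families $\cX_0=\{X\},\cX_1,\dots,\cX_k$ of non-empty subsets of $X$ such that:
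\begin{enumerate}
\item Every member of $\cX_{j-1}$ is the union of two $r_j$-disjoint families of members of $\cX_j$, called its children.
\item The members of $\cX_k$ have uniformly bounded diameter.
\end{enumerate}
We regard the families as indexed, so that every member has a unique parent. A member of $\cX_j$ then has a colour in $\{0,1\}^j$, which records the families to which it and its ancestors belong. Let $K_j$ be the $2^j$-coloured complex with vertex set $\cX_j$ whose simplices are all sets with at most one vertex of each colour.

\subsection{Squeezing along a decomposition}

\begin{prop}\label{prop:fdc}
For all $s>0$ and $D$ there are $C$ and $R$ with the following property. Let $(\alpha,z)$ be an $s$-automaton over $X$, with sites $I$, and let $\eta>0$. Then there are a spin system $I'$, a finite-to-one map $p\colon I'\to I$, a map $\mu\colon I'\to P_R(X)$ and an automorphism $\theta$ of $I'$ such that:
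\begin{enumerate}
\item The support of $\mu(i)$ lies within distance $R$ of $z(p(i))$ for all $i$, and $\theta$ has $\mu$-spread at most $\eta$.
\item The second assertion of Proposition~\ref{prop:squeeze} holds with this constant $C$.
\item If $\alpha$ is given as a product of $D$ layers of $z$-width at most $s$, then $\theta$ is a product of $C$ layers of $\mu$-width at most $\eta$.
\end{enumerate}
\end{prop}
\begin{proof}
We first choose the scales. Set $s_0:=s$, $D_0:=D$ and $t_0:=r_0:=0$. Inductively, let $E_j$ be the constant of Proposition~\ref{prop:squeeze} for $2^{j+1}$ colours and $D_j$ layers. We choose
\[r_{j+1}>\max\{r_j,\ 8(t_j+s_j),\ 64E_js_j\}\]
and set $s_{j+1}:=E_js_j$, $D_{j+1}:=E_j$ and $t_{j+1}:=r_{j+1}/4$. We fix families $\cX_0,\dots,\cX_k$ for this sequence. All these data depend only on $s$ and $D$.

We claim that for every $j\le k$ and every $\eta>0$ there are a system $I_j$, finite-to-one over $I$, an automorphism $\theta_j$ of it, and a map $\mu_j\colon I_j\to K_j$ such that:
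\begin{enumerate}
\item[--] If $P$ lies in $\supp\mu_j(i)$, then $d(z(i),P)\le t_j$.
\item[--] $\theta_j$ has $z$-spread at most $s_j$ and $\mu_j$-spread at most $\eta$. In the situation of 3 it is a product of $D_j$ layers whose widths obey the same bounds.
\item[--] Assertion 2 holds for $\theta_j$, with a constant depending only on $s$, $D$ and $j$.
\end{enumerate}
Here $z$ is pulled back to $I_j$. For $j=0$ the complex is a point and we take $\theta_0:=\alpha$.

For the induction step we take the data for $j$ and $\eta=1/(2E_j)$, and abbreviate $r:=r_{j+1}$. For a member $P$ of $\cX_j$ and a point $u$ of $X$ with $d(u,P)\le r/8$ we set
\[\chi_P(u):=\sum_{P'\text{ child of }P}\max\Big(1-\frac{4\,d(u,P')}{r},\,0\Big)P'\ ,\qquad\nu_P(u):=\frac{\chi_P(u)}{\|\chi_P(u)\|}\ .\]
We have $\|\chi_P(u)\|\ge1/2$. If $u,u'$ are two such points with $d(u,u')\le s_j$, then at most one child from each of the two families occurs in $\chi_P(u)$ or $\chi_P(u')$. Hence $\|\chi_P(u)-\chi_P(u')\|\le8s_j/r$, and so
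\[\|\nu_P(u)-\nu_P(u')\|\le32s_j/r\le1/(2E_j)\ .\]
We define
\[\tilde\mu\colon I_j\to K_{j+1}\ ,\qquad\tilde\mu(i):=\sum_P\mu_j(i)(P)\;\nu_P(z(i))\ .\]
Let $i,i'$ be coupled by $\theta_j$, or lie in the support of a common gate. Since $t_j+s_j\le r/8$, the measures $\nu_P(z(i))$ and $\nu_P(z(i'))$ are defined for all $P$ in the support of $\mu_j(i)$ or $\mu_j(i')$. It follows that
\[\|\tilde\mu(i)-\tilde\mu(i')\|\le\|\mu_j(i)-\mu_j(i')\|+1/(2E_j)\le1/E_j\ .\]
Moreover, the members of $\supp\tilde\mu(i)$ lie within distance $t_{j+1}$ of $z(i)$. Proposition~\ref{prop:squeeze}, applied to $\theta_j$ and $\tilde\mu$, now gives the claim for $j+1$ and any $\eta$.

Finally, let $B$ bound the diameters of the members of $\cX_k$, and set $R:=2(t_k+B)$. We choose a point in every member of $\cX_k$ and push the measures $\mu_k(i)$ forward to $X$. This does not increase $\ell^1$-distances, and it yields the map $\mu$.
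\end{proof}

\subsection{Proof of Theorem \ref{thm:fdc}}

Let $(\alpha,z)$ be an automaton of finite spread over $X$. We apply Proposition~\ref{prop:fdc} with $\eta$ so small that $(\theta,\mu)$ defines a class in $Q(P_R(X))$. The maps $\rho\mu$ and $zp$ are at bounded distance. Hence $\beta_X$ sends this class to the class of $(\theta,zp)$, which is the class of $(\alpha,z)$. So $\beta_X$ is surjective.

Now consider a class in $Q(P_{R_0}(X))$ which vanishes in $Q^b(X)$. For all small $\delta\le\delta_0$ we represent it by a $\delta$-automaton $\alpha_\delta$. By Lemma~\ref{lem:regroup}, after adding ancillas, $\alpha_\delta\otimes\alpha_{\delta_0}^{-1}$ is a product of a bounded number of layers of width at most $2R_0$ over $X$. By assumption, $\alpha_{\delta_0}$ is trivial over $X$. So there are $s$ and $D$, independent of $\delta$, such that after adding ancillas $\alpha_\delta$ has spread at most $s$ over $X$ and is a product of $D$ layers of width at most $s$ over $X$. We place the ancillas which come from $X$ at the corresponding vertices. We denote the resulting position map to $P_{R_0}(X)$ by $\pi$, so that $z=\rho\pi$.

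Let $C$ and $R\ge R_0$ be the constants of Proposition~\ref{prop:fdc} for $s$ and $D$. We apply the proposition with $\eta:=\delta/C$. Then $(\theta,\mu)$ is $\delta$-trivial. Assertion 2 for $x=\pi$ shows that $(\theta,\pi p)$ is a $C\delta$-automaton which is $C\delta$-equivalent to $\alpha_\delta$.

The measures $\mu(i)$ and $\pi(p(i))$ are both supported within distance $R$ of $z(p(i))$. So we can apply Proposition~\ref{prop:homotopy} to the straight line between them in $P_{2R}(X)$. It follows that $\alpha_\delta$ is $C'\delta$-trivial over $P_{2R}(X)$, where $C'$ and $R$ do not depend on $\delta$. Taking $\delta$ small, we see that the class vanishes in $Q(P_{2R}(X))$.\qed

\begin{kor}\label{kor:lattice}
We have $Q(\R^d)\cong Q^b(\Z^d)$.
\end{kor}
\begin{proof}
The lattice $\Z^d$ has finite decomposition complexity \cite{GTY}. For large $R$, a periodic triangulation with vertex set $\Z^d$ gives a proper Lipschitz map $\R^d\to P_R(\Z^d)$. Taking barycentres gives a proper Lipschitz map in the other direction. The two compositions are connected to the identity of $\R^d$, and to the inclusion into a larger Rips complex, by straight lines of bounded length. Proposition~\ref{prop:homotopy} therefore yields $Q(\R^d)\cong\colim_RQ(P_R(\Z^d))$.
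\end{proof}

\section{The homology theory}

\subsection{Exactness}

Every continuous map between finite complexes is homotopic to a piecewise linear one, and homotopic piecewise linear maps are connected by a piecewise linear homotopy. Such maps are Lipschitz. By Proposition~\ref{prop:homotopy}, $Q$ is therefore a homotopy invariant functor on finite complexes. It vanishes on the point, since an automaton over a point is a gate of width zero.

Let $L$ be a subcomplex of a finite complex $K$, and let $CL$ be its cone.

\begin{prop}\label{prop:exact}
The sequence $Q(L)\to Q(K)\to Q(K\cup CL)$ is exact.
\end{prop}
\begin{proof}
The composition factors through $Q(CL)=0$. For the converse we can assume, after a subdivision, that $L$ is a full subcomplex. Consider a class in the kernel. For arbitrarily small $\delta$ it has a representative $\alpha$ such that $\alpha\otimes\id$ is a product of layers over $K\cup CL$ of total width at most $\delta$.

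Take the upward closure of the set of gates whose support contains a site in $CL$. Let $\gamma''$ be the circuit formed by these gates, and let $\gamma'$ be the circuit formed by the remaining ones. Then $\gamma'$ is a circuit over $K$, and
\[\gamma''=(\alpha\otimes\id)\,\gamma'^{-1}\ .\]
The left-hand side is supported within distance $\delta$ of $CL$, while the right-hand side is supported over $K$. So $\alpha$ has the same class in $Q(K)$ as a $\delta$-automaton whose sites all give mass at least $1-\delta$ to the vertices of $L$. We restrict these measures to $L$ and normalize them. Proposition~\ref{prop:homotopy}, applied to the straight line, shows that the class comes from $Q(L)$.
\end{proof}

\subsection{Unrolling a circle}

Let $Y=T^j\times\R^k$ and $S^1=\R/\Z$. An automaton $\beta$ of small spread over $Y\times S^1$ has a lift $\tilde\beta$ to $Y\times\R$. Its value on the algebra of a site is obtained from that of $\beta$ by identifying a small ball with its image under the covering. The values at two different sites commute: either they have disjoint supports, or both lie in a ball which the covering maps injectively. Lifting respects compositions of small spread, so $\tilde\beta$ is an automorphism. It also sends layers to layers. We thus get a homomorphism
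\[u\colon Q(Y\times S^1)\to Q(Y\times\R)\ .\]

\begin{prop}\label{prop:unroll}
The projection to $Y$ and $u$ induce an isomorphism
\[Q(Y\times S^1)\cong Q(Y)\oplus Q(Y\times\R)\ .\]
\end{prop}
\begin{proof}
The inclusion of $Y\times\{0\}$ splits the projection. So it suffices to show that $u$ is surjective and that its kernel is the image of $Q(Y)$. All spreads and total widths below are taken to be very small.

Suppose that an automaton over $Y\times\R$ fixes all sites over an interval which is much longer than its spread. Then it is the tensor product of two automata over half-lines, and its class vanishes by Proposition~\ref{prop:flasque}. In particular, $u$ vanishes on the image of $Q(Y)$.

Assume that $\tilde\beta\otimes\id$ is a circuit. Let $\gamma$ be formed by the downward closure of the gates which meet $Y\times[1/4,3/4]$. Then $(\tilde\beta\otimes\id)\gamma^{-1}$ fixes all sites over $[1/4,3/4]$. Since $\gamma$ is supported over $(0,1)$, we can copy it, together with the ancillas over $(0,1)$, to $Y\times S^1$. There $(\beta\otimes\id)\gamma^{-1}$ is supported over an arc. Contracting the arc shows that the class of $\beta$ comes from $Q(Y)$.

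It remains to show surjectivity. Let $\alpha$ be a $\delta$-automaton over $Y\times\R$, and let $S$ be the set of sites over $[0,1/2]$. We consider $[\alpha]_S$ and discard the sites at distance more than $2\delta$ from $S$. Let $q\colon\R\to[0,1/2]$ be the nearest point retraction. We place the two copies of a site with position $(v,t)$ at $(v,q(t))$ and $(v,-q(t))$ in $Y\times S^1$. By the third part of Lemma~\ref{lem:swap}, different copies are only coupled near $t=0$ and $t=1/2$. So we obtain an automaton $\beta$ over $Y\times S^1$ whose spread is bounded by a constant multiple of $\delta$.

Over $[1/8,3/8]$, the automata $\tilde\beta$ and $\alpha$ have the same sites, and they act on them in the same way. Let $S'$ be the set of sites over $[3/16,5/16]$. Then $[\alpha]_{S'}$ is a circuit on the system of $\alpha\otimes\tilde\beta^{-1}$, and $[\alpha]_{S'}^{-1}(\alpha\otimes\tilde\beta^{-1})$ fixes all sites over $[7/32,9/32]$. So its class vanishes, and $u$ sends the class of $\beta$ to the class of $\alpha$.
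\end{proof}

\subsection{Proof of Theorem \ref{thm:homology}}

We have already shown the first assertion. The second follows by applying Proposition~\ref{prop:exact} to the Puppe sequence of the inclusion of $L$ into $K$.

Iterating Proposition~\ref{prop:unroll} gives an isomorphism
\begin{equation}\label{eq:torus1}
Q(T^d)\cong\bigoplus_{\emptyset\ne J\subseteq\{1,\dots,d\}}Q(\R^J)\ .
\end{equation}
Its component for $J$ is the projection to $T^J$ followed by the lift to $\R^J$. Together with Corollary~\ref{kor:lattice} this proves the formula for the torus.

For the sphere, let $F:=Q(\Sigma^j-)$ for some $j\ge0$, and let $A$ and $B$ be pointed finite complexes. By exactness we have $F(A\vee B)\cong F(A)\oplus F(B)$. The two projections then show that $F(A\vee B)\to F(A\times B)$ is split injective. The same holds with $j+1$ in place of $j$, so the long exact sequence yields
\[F(A\times B)\cong F(A)\oplus F(B)\oplus F(A\wedge B)\ .\]
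By induction on $d$, for all $j$ simultaneously, we obtain an isomorphism
\begin{equation}\label{eq:torus2}
Q(T^d)\cong\bigoplus_{\emptyset\ne J\subseteq\{1,\dots,d\}}Q(S^{|J|})\ .
\end{equation}
Its component for $J$ is the projection to $T^J$ followed by the collapse onto the top cell.

In both \eqref{eq:torus1} and \eqref{eq:torus2}, the summand for $J=\{1,\dots,d\}$ is the intersection of the kernels of the $d$ projections $Q(T^d)\to Q(T^{d-1})$. Hence $Q(S^d)\cong Q(\R^d)\cong Q^b(\Z^d)$.\qed

\begin{rem}
By \cite{GNVW} and \cite{FH} we have $Q(S^1)\cong\mathbb Q_{>0}$ and $Q(S^2)=0$. So the automata of small range on the three-dimensional torus are classified by $(\mathbb Q_{>0})^3\oplus Q^b(\Z^3)$. Furthermore, \eqref{eq:torus1} shows that every class in $Q^b(\Z^d)$ has a translation invariant representative.
\end{rem}

\end{document}
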